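\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\na}{\nabla}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ang}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[A two-time bound for the cubic wave equation]{A two-time scattering bound for the $3d$ cubic wave equation}
\author{Claude}
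\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing and defocusing cubic wave equations on $\R^{1+3}$ at the critical regularity $\dot H^{\frac12}\times\dot H^{-\frac12}$. We show that the $L^4_{t,x}$ norm of a radial solution on a compact time interval is at most an absolute constant times the sum of its critical norms at the two endpoints. Nothing is assumed at intermediate times. The critical norm can be weakened to a Besov norm, in which the estimate is optimal. A polynomial bound of the same kind holds without symmetry when the norm includes one angular derivative. We deduce that these norms grow logarithmically along every non-scattering solution, at a rate that is sharp for global solutions. The proof does not use concentration compactness.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of
\begin{equation}\label{eq}
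u_{tt}-\Delta u+\mu u^3=0,\qquad (t,x)\in\R^{1+3},
\end{equation}
where $\mu=1$ (defocusing) or $\mu=-1$ (focusing). We write $\vec u=(u,u_t)$. The scaling $u\mapsto\la^{-1}u(t/\la,x/\la)$ preserves both the equation and the norm of
\[
\HH:=\dot H^{\frac12}\times\dot H^{-\frac12}(\R^3).
\]
Data in $\HH$ generate a unique solution on a maximal interval $(T_-,T_+)$. This solution is global and scatters in the future exactly when $u\in L^4([0,T_+)\times\R^3)$.

Dodson and Lawrie \cite{DL} proved that a radial solution with
\begin{equation}\label{type2}
\sup_{T_-<t<T_+}\|\vec u(t)\|_{\HH}<\infty
\end{equation}
is global and scatters. Their argument needs the bound at every time, and it gives no explicit estimate for the $L^4$ norm. We show that two times suffice, and that the estimate is linear, as it is for free waves.

We also treat non-radial solutions. Let $\ang\Omega:=(1-\Delta_{\Sp^2})^{1/2}$, and let $\HH_\Omega$ be the space with norm $\|\ang\Omega\vec v\|_{\HH}$. This norm is scale invariant and equals the $\HH$ norm on radial functions. The operators $\ang\Omega$ and $|\na|$ commute, so for $j\in\Z$ and $2\le\nu\le\infty$ we may define
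\[
P_j:=\one_{[2^j,2^{j+1})}\big(\ang\Omega^2|\na|^{-1}\big),\qquad
\|\vec v\|_{\B_\nu}:=\big\|\big(\|P_j\vec v\|_{\HH_\Omega}\big)_{j}\big\|_{\ell^\nu(\Z)}.
\]
Then $\|\vec v\|_{\B_\nu}\le\|\vec v\|_{\B_2}=\|\vec v\|_{\HH_\Omega}$. On radial functions, the $\B_\nu$ norm is the Besov norm of $\dot B^{1/2}_{2,\nu}\times\dot B^{-1/2}_{2,\nu}$. The flow preserves $\HH_\Omega$; see Lemma~\ref{approx}. Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $u$ solve \eqref{eq}, with either sign, on $I=[t_0,t_1]$. Assume that $\vec u(t_0)\in\HH_\Omega$, and set
\[
A:=\|\vec u(t_0)\|_{\B_4}+\|\vec u(t_1)\|_{\B_4}.
\]
Then
\begin{equation}\label{general}
\|u\|_{L^4(I\times\R^3)}\le C\big(A+A^{\frac32}\big).
\end{equation}
If $u$ is radial, then
\begin{equation}\label{radial}
\|u\|_{L^4(I\times\R^3)}\le CA\le C\big(\|\vec u(t_0)\|_{\HH}+\|\vec u(t_1)\|_{\HH}\big).
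\end{equation}
\end{thm}

Letting $t_0\to T_-$ and $t_1\to T_+$ in \eqref{radial} recovers the theorem of \cite{DL}, with \eqref{type2} needed only along one sequence of times in each direction. A localized form of Theorem~\ref{main} gives a rate of divergence.

\begin{thm}\label{growth}
There is an absolute constant $c>0$ with the following property. Let $u$ solve \eqref{eq} with $\vec u(0)\in\HH_\Omega$, and suppose that $u\notin L^4([0,T_+)\times\R^3)$. Put $\mathcal L(t)=\log t$ if $T_+=\infty$, and $\mathcal L(t)=|\log(T_+-t)|$ otherwise. Then
\begin{equation}\label{rate}
\liminf_{t\to T_+}\frac{\|\vec u(t)\|_{\B_\nu}}{\mathcal L(t)^{1/\nu}}\ge c
\qquad\text{for every }2\le\nu<\infty.
\end{equation}
\end{thm}

\begin{rem}\label{r:sharp}
In Section~\ref{s:sharp} we check that an explicit global radial solution of the focusing equation, from the family found by Duyckaerts and Negro \cite{DN}, satisfies
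\begin{equation}\label{example}
\|u\|_{L^4([0,t]\times\R^3)}\simeq(\log t)^{\frac14},\qquad
\|\vec u(t)\|_{\B_\nu}\lesssim(\log t)^{\frac1\nu}
\end{equation}
for $t\ge2$ and $2\le\nu\le\infty$. Hence the bound $CA$ in \eqref{radial} cannot be replaced by $o(A)$ for large $A$, nor by any locally bounded function of the $\B_\nu$ norms with $\nu>4$. Likewise, the rate in \eqref{rate} is optimal for every $\nu$ when $T_+=\infty$, and boundedness in $\B_\infty$ does not imply scattering.
\end{rem}

\begin{rem}
The natural complete statement would be a two-time bound for all solutions in $\HH$, with no angular derivative. We do not prove this, and we do not know whether it is true for the focusing sign. We also do not claim that the exponent $\frac32$ in \eqref{general}, or the rate in \eqref{rate} when $T_+<\infty$, is optimal.
\end{rem}

\subsection{History of the problem}

The local theory in $\HH$ is due to Lindblad and Sogge \cite{LS}. For the nonlinearity $\pm|u|^{p-1}u$ in three dimensions, the radial analogues of the theorem in \cite{DL} were obtained by Shen \cite{Shen13} for $3<p<5$, and by Duyckaerts, Kenig and Merle \cite{DKM} for the focusing equation with $p>5$. Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} removed the symmetry assumption for the defocusing equation with $3<p<5$. For the defocusing cubic equation, Dodson \cite{Dod} proved that all radial data in $\HH$ scatter, with a uniform bound obtained from a profile decomposition. Our results are therefore mainly of interest for the focusing sign. There, finite time blow-up rules out a bound in terms of a single time.

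It is conjectured that for $p\ne5$ the critical norm of a non-scattering solution tends to infinity, and is not merely unbounded; see the introduction of \cite{DY}. For radial solutions, Duyckaerts and Roy \cite{DRoy} proved this when $p>5$. Duyckaerts and Yang \cite{DY} proved a version for $p>3$, $p\ne5$, in a different scale invariant norm. Both results are qualitative, and neither covers $p=3$. Killip, Stovall and Visan \cite{KSV} showed, without symmetry, that the critical norm cannot remain bounded when a finite energy solution blows up in finite time.

Duyckaerts and Negro \cite{DN} constructed global non-scattering solutions of the focusing cubic equation whose $\HH$ norm grows like $(\log t)^{1/2}$. By analogy with the theorem of Merle and Rapha\"el \cite{MR} for the Schr\"odinger equation, they conjectured that a bound $\|\vec u(t)\|_{\HH}\lesssim(\log t)^{\gamma}$ forces scattering for some $\gamma>0$. Theorem~\ref{growth} confirms this for radial solutions in the optimal range $\gamma<\frac12$. For non-radial solutions it gives the same conclusion with $\HH_\Omega$ in place of $\HH$.

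\subsection{Outline of the proof of Theorem~\ref{main}}

We continue $u$ as a free wave before $t_0$ and after $t_1$. The extension has an incoming radiation field $f$, determined by $\vec u(t_0)$, and an outgoing radiation field $g$, determined by $\vec u(t_1)$. From now on $p=t-r$ and $q=t+r$ denote null coordinates. We subtract one radiation field from each null derivative of $ru$:
\[
\al=\partial_q(ru)-f'(q),\qquad\be=\partial_p(ru)-g'(p).
\]
In Section~\ref{s:virial} we derive three scale invariant identities, for the space-time integrals of $\al^2$, $\be^2$ and $\al\be$. For the focusing sign, none is coercive by itself. When they are added, the quartic terms cancel and the positive form $\al^2+\al\be+\be^2$ remains.

The first two identities use the $r$-weighted multipliers of Dafermos and Rodnianski \cite{DR}; compare also the inward/outward energy of Shen \cite{Shen19}. The sum of the three is a renormalization of the virial identity used in \cite[Section 6]{DL}. Pairing a quantity integrated from the past with one integrated from the future is in the spirit of the double Duhamel argument \cite{Tao07,DL}.

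The identities contain pairings with $f'$ and $g'$, which have only $-\frac12$ derivatives. On each dyadic range of radii we split $f$ and $g$ into a finite energy part and a small rough part. This is the Fourier truncation idea of Bourgain \cite{Bou}, which was applied to \eqref{eq} in \cite{KPV,Dod}. The rough part is controlled by the flux of $u^4$ through light cones. In the non-radial focusing case the energy flux has no sign, and in Section~\ref{s:flux} we recover a weaker flux bound from a second identity. This loss produces the exponent $\frac32$ in \eqref{general}.

\section{Preliminaries}

\subsection{Harmonic analysis}

For $\ell\in\{1,2,4,\dots\}$ let $Q_\ell:=\one_{[\ell,2\ell)}(\ang\Omega)$. Bernstein's inequality on the sphere states that
\begin{equation}\label{bern}
\|Q_\ell h\|_{L^\sigma(\Sp^2)}\lesssim\ell^{1-\frac2\sigma}\|Q_\ell h\|_{L^2(\Sp^2)},\qquad2\le\sigma\le\infty.
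\end{equation}

\begin{lem}\label{annulus}
For $\vec v=(v_0,v_1)\in\HH_\Omega$ and $k\in\Z$,
\[
\Big(\int_{|x|\simeq2^k}|x|\,v_0^4\,dx\Big)^{\frac14}\lesssim\sum_j2^{-\frac{|j-k|}4}\|P_j\vec v\|_{\HH_\Omega}.
\]
\end{lem}

\begin{proof}
By scaling we take $k=0$. Write $c_j=\|P_j\vec v\|_{\HH_\Omega}$. The function $h=P_jQ_\ell v_0$ has frequency $\simeq\la:=2^{-j}\ell^2$, and $\|h\|_{L^2}\lesssim\la^{-1/2}\ell^{-1}c_j$. If $j\ge0$, Bernstein's inequality in $\R^3$ gives
\[
\|h\|_{L^4}\lesssim\la^{\frac34}\|h\|_{L^2}\lesssim2^{-\frac j4}\ell^{-\frac12}c_j.
\]
If $j<0$, then $\la\ge1$. Now \eqref{bern} and the one-dimensional Gagliardo--Nirenberg inequality in $r$ give
\[
\|h\|_{L^4(|x|\simeq1)}\lesssim\ell^{\frac12}\|h\|_{L^4_rL^2_\om(r\simeq1)}\lesssim\ell^{\frac12}\la^{\frac14}\|h\|_{L^2}\lesssim2^{\frac j4}\ell^{-1}c_j.
\]
Summing in $\ell$ and $j$ proves the lemma.
\end{proof}

\subsection{Strichartz estimates}

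The free propagator $S(t)$ is unitary on $\HH_\Omega$ and commutes with $P_j$. Let $\Box=\partial_t^2-\Delta$, and let
\[
\Box^{-1}F(t):=\int_{-\infty}^t\frac{\sin((t-s)|\na|)}{|\na|}F(s)\,ds
\]
be its retarded inverse. We use the estimates of Strichartz \cite{Str70,Str77}:
\begin{gather}
\big\||\na|^{-1}\sin(t|\na|)h\big\|_{L^4(\R^3)}\lesssim|t|^{-\frac12}\|h\|_{L^{4/3}(\R^3)},\label{disp}\\
\|v\|_{L^4(I\times\R^3)}+\|\vec v\|_{L^\infty(I;\HH)}\lesssim\|\vec v(t_0)\|_{\HH}+\|\Box v\|_{L^{4/3}(I\times\R^3)}.\label{str}
\end{gather}
The next lemma is needed only for Theorem~\ref{growth}. Put $\mathcal A_k:=\{2^k\le|x|<2^{k+1}\}$.

\begin{lem}\label{offdiag}
If $F$ is supported in $\R\times\mathcal A_k$, then
\[
\|\Box^{-1}F\|_{L^4(\R\times\mathcal A_j)}\lesssim2^{-\frac{|j-k|}4}\|F\|_{L^{4/3}}.
\]
\end{lem}

\begin{proof}
By \eqref{str}, duality, time reversal and scaling, we may assume $k=0$ and $j\ge4$. Let $F_n=\one_{[n,n+1)}(t)F$. By the sharp Huygens principle, $\Box^{-1}F_n$ is supported where $|t-n-|x||\le3$, and these sets have bounded overlap. For $x\in\mathcal A_j$ the support condition forces $t-n\simeq2^j$. So \eqref{disp} yields
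\[
\|\Box^{-1}F_n\|_{L^4(\R\times\mathcal A_j)}\lesssim2^{\frac j4}2^{-\frac j2}\|F_n\|_{L^{4/3}}.
\]
We sum the fourth powers and use $\ell^{4/3}\subset\ell^4$.
\end{proof}

\subsection{Local theory}

A solution on $I$ is a function with $\vec u\in C(I;\HH)$ which lies in $L^4_{t,x}$ on compact subintervals and satisfies the Duhamel formula. We use the following standard consequences of \eqref{str}; see \cite{LS}. If $u$ is a solution on a compact interval $I\ni t_0$, then all data near $\vec u(t_0)$ in $\HH$ generate solutions on $I$, and the solution map into $C(I;\HH)\cap L^4(I\times\R^3)$ is continuous. Data in $C_0^\infty\times C_0^\infty$ generate smooth solutions with compact spatial support.

\begin{lem}\label{approx}
Let $u$ be a solution on $I=[t_0,t_1]$ with $\vec u(t_0)\in\HH_\Omega$. Then $\vec u\in C(I;\HH_\Omega)$. Moreover, $u$ is the limit in $C(I;\HH_\Omega)\cap L^4(I\times\R^3)$ of solutions $u_n$ with $\vec u_n(t_0)\in C_0^\infty\times C_0^\infty$. These can be taken radial if $u$ is radial.
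\end{lem}

\begin{proof}
The projection onto spherical harmonics of bounded degree preserves $C_0^\infty$ and is bounded from $\HH$ to $\HH_\Omega$. We can therefore choose test data converging to $\vec u(t_0)$ in $\HH_\Omega$, radial if $u$ is radial. The corresponding solutions converge to $u$ in $C(I;\HH)\cap L^4$.

The rotation derivatives $v_n=(x_a\partial_b-x_b\partial_a)u_n$ solve $\Box v_n=-3\mu u_n^2v_n$, and $u_n^2\to u^2$ in $L^2_{t,x}$. Divide $I$ into finitely many intervals on which $\|u\|_{L^4}$ is small. Applying \eqref{str} on each shows that $v_n$ is bounded, and then Cauchy, in $C(I;\HH)\cap L^4$.
\end{proof}

\section{Radiation fields}\label{s:rad}

In Sections~\ref{s:rad}--\ref{s:virial}, $u$ is a nonzero solution on $I=[t_0,t_1]$ with $\vec u(t_0)\in C_0^\infty\times C_0^\infty$. We use two small parameters $\eta,\e\in(0,\frac1{10}]$ and put $\de=\eta/10$. They will be fixed in Proposition~\ref{coercive}. Until then, implicit constants do not depend on them unless this is indicated. Define
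\begin{equation}\label{env}
c_j:=\|P_j\vec u(t_0)\|_{\HH_\Omega}+\|P_j\vec u(t_1)\|_{\HH_\Omega},\qquad
d_k:=\sum_j2^{-\de|j-k|}c_j.
\end{equation}
The sequence $d_k$ is a frequency envelope in the sense of Tao \cite{Tao01}. It satisfies
\begin{equation}\label{envprop}
d_j\le2^{\de|j-k|}d_k,\qquad\|d\|_{\ell^\nu}\lesssim\de^{-1}\|c\|_{\ell^\nu}.
\end{equation}

\subsection{The equation in null coordinates}

Extend $u$ to $\R^{1+3}$ by solving the free equation outside $I$. The extension is $C^1$ and piecewise smooth, and $\Box u=-\mu\one_Iu^3$, where $\one_I=\one_I(t)$. With $x=r\om$, set
\[
p=t-r,\qquad q=t+r,\qquad\rho=q-p=2r,\qquad\psi=ru.
\]
Then
\begin{equation}\label{null}
\psi_{pq}=G:=\rho^{-2}\NN(\psi),\qquad\NN(\phi):=\Delta_\om\phi-\mu\one_I\phi^3.
\end{equation}

We write $\iint$ for integration over $\{\rho>0\}\times\Sp^2$ against $dp\,dq\,d\om=2\,dt\,dr\,d\om$. Thus $\iint\rho^{-2}\one_I\psi^4=\frac12\|u\|_{L^4(I\times\R^3)}^4$. Integrals over a cone $\{q=q_0\}$ are taken against $dp\,d\om$. Integrals over $\Gamma:=\{t=t_0\}\cup\{t=t_1\}$ are taken against $dr\,d\om$.

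Let
\[
W(\phi):=\tfrac12|\na_\om\phi|^2+\tfrac\mu4\one_I\phi^4.
\]
For a Lipschitz weight $a=a(\rho)$, integration by parts gives
\begin{equation}\label{ibp}
\begin{split}
\iint a\,\NN(\phi)\phi_q&=\iint a'W(\phi)+O\Big(\int_\Gamma|a|\phi^4\Big),\\
\iint a\,\NN(\phi)\phi_p&=-\iint a'W(\phi)+O\Big(\int_\Gamma|a|\phi^4\Big),
\end{split}
\end{equation}
provided there are no contributions from $\rho=0$ or from infinity. If we integrate only over $\{q<q_0\}$, the first formula acquires the term $-\int_{q=q_0}aW(\phi)$, and the second keeps its form.

\subsection{Incoming and outgoing waves}

We recall the radiation field of Friedlander \cite{Fri}. Let $v$ be a free wave with data $(v_0,v_1)\in C_0^\infty\times C_0^\infty$ at $t=0$. For $t>0$ and large $r$, the function $rv$ is smooth in $(1/r,\,t-r,\,\om)$ up to $1/r=0$, and it is compactly supported in $s=t-r$. Its value at $1/r=0$ is
\[
\frac1{4\pi}\big(\mathsf Rv_1-\partial_s\mathsf Rv_0\big)(-s,\om),\qquad\text{where}\quad\mathsf Rh(s,\om):=\int_{x\cdot\om=s}h.
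\]
This map commutes with rotations. By the Fourier slice theorem, it turns $|\na|$ into $|\partial_s|$, and it is a constant multiple of an isometry from $\HH$ to $\dot H^{1/2}_sL^2_\om$.

Applying this in both time directions, we obtain functions in $C_0^\infty(\R\times\Sp^2)$,
\[
f(q,\om):=\lim_{p\to-\infty}\psi,\qquad g(p,\om):=\lim_{q\to+\infty}\psi.
\]
Inside $\iint$, the function $f$ and its pieces are always evaluated at $(q,\om)$, and $g$ and its pieces at $(p,\om)$. A prime on these functions denotes the derivative in the first variable. Define
\begin{equation}\label{ab}
\al:=\psi_q-f',\qquad\be:=\psi_p-g',\qquad\text{so that}\qquad\al_p=\be_q=G.
\end{equation}

The following qualitative facts justify our integrations by parts. For some $R<\infty$, the functions $\psi,\al,\be$ are bounded and supported in $\{|p|\le R\}\cup\{|q|\le R\}$. Also $\psi,\na_\om\psi=O(\min(\rho,1))$, and
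\begin{equation}\label{qual}
\al,\be=O(\rho^{-1}),\quad G=O(\rho^{-2})\qquad\text{as }\rho\to\infty.
\end{equation}
The constants here depend on $u$, and they do not enter our estimates.

Let $f_j:=\one_{[2^j,2^{j+1})}(\ang\Omega^2|\partial_s|^{-1})f$, and define $g_j$ in the same way.

\begin{lem}\label{pieces}
For $\sigma\in\{2,4,6\}$,
\[
\|f_j'\|_{L^2_sL^2_\om}\lesssim2^{-\frac j2}c_j,\qquad
\|f_j\|_{L^2_sH^2_\om}\lesssim2^{\frac j2}c_j,\qquad
\|f_j\|_{L^\sigma_sL^\infty_\om}\lesssim2^{\frac j\sigma}c_j.
\]
The same bounds hold for $g_j$.
\end{lem}

\begin{proof}
We have $\||\partial_s|^{1/2}\ang\Omega f_j\|_{L^2}\lesssim c_j$, and $|\partial_s|\simeq2^{-j}\ang\Omega^2$ on the spectrum of $f_j$. The first two bounds follow by Plancherel's theorem. For the third, \eqref{bern} and Bernstein's inequality in $s$ give
\[
\|Q_\ell f_j\|_{L^\sigma_sL^\infty_\om}\lesssim\ell\,(2^{-j}\ell^2)^{\frac12-\frac1\sigma}\,2^{\frac j2}\ell^{-2}c_j=2^{\frac j\sigma}\ell^{-\frac2\sigma}c_j,
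\]
which is summable over dyadic $\ell$.
\end{proof}

Our goal is to estimate the quantities
\[
E_k:=\iint_{\Sigma_k}e,\qquad\Sigma_k:=\{2^{k-2}<\rho<2^{k+2}\}\times\Sp^2,
\]
where
\[
e:=\al^2+\be^2+\rho^{-2}\big(\psi^2+|\na_\om\psi|^2+\one_I\psi^4\big).
\]

\subsection{The choice of truncation}

Set
\[
\kappa=2\ \text{ if $u$ is radial},\qquad\kappa=4\ \text{ otherwise}.
\]
For $k\in\Z$, let $i(k)$ be the largest integer $i\le k$ such that
\begin{equation}\label{threshold}
d_i\le\e\,2^{(k-i)/\kappa}.
\end{equation}
It exists because the sequence $d$ is bounded. Put
\[
K_k:=2^{k-i(k)},\qquad L_k:=K_k^{\frac12}d_{i(k)},\qquad D_k:=L_k^2+d_k^4.
\]
By \eqref{envprop} we have $d_k\le L_k$, with equality if $i(k)=k$.

\begin{lem}\label{cost}
We have
\[
\sum_{k:\,i(k)<k}L_k^2\lesssim_\e\sum_id_i^{2+\kappa},\qquad D_k\lesssim_\e d_k^2+d_k^8.
\]
\end{lem}

\begin{proof}
Only the indices with $i=i(k)<k$ need attention. For these, \eqref{threshold} fails at $i+1$, so $K_k\lesssim_\e d_i^\kappa$. For fixed $i$, the numbers $L_k^2=2^{k-i}d_i^2$ therefore sum to $O_\e(d_i^{2+\kappa})$. This proves the first bound.

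Since $d_i\le K_k^\de d_k$, we also have $1\le K_k^{1-\kappa\de}\lesssim_\e d_k^\kappa$. Thus $d_k\gtrsim_\e1$ and $K_k\lesssim_\e d_k^5$. It follows that $L_k^2\le K_k^{1+2\de}d_k^2\lesssim_\e d_k^8$.
\end{proof}

\section{Control of the radiation via a flux estimate}\label{s:flux}

In this section we bound the terms through which $f$ and $g$ enter the virial identity.

\begin{prop}\label{pairings}
Suppose that $\e$ is smaller than a suitable absolute constant. Let $a=a(\rho)$ be Lipschitz and supported in $[2^{k-1},2^{k+1}]$, with $|a|+|\rho a'|\le1$. Then
\[
\Big|\iint a\rho\,Gf'\Big|+\Big|\iint a\rho\,Gg'\Big|+\Big|\iint a\,\al g'\Big|\lesssim\e E_k+\e^{-3}D_k.
\]
\end{prop}

Rescaling $u$ by a power of two dilates the null coordinates and shifts the indices of all our sequences. It leaves the three integrals unchanged. We may therefore take $k=0$ throughout this section. We drop the index $k$, and write $i=i(0)$ and $d=d_i$.

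Decompose
\[
f^\sharp:=\sum_{j\le i}f_j,\qquad f^\flat:=f-f^\sharp,
\]
and likewise $g=g^\sharp+g^\flat$. All these functions lie in $H^n(\R\times\Sp^2)$ for every $n$. By Lemma~\ref{pieces} and \eqref{env},
\begin{equation}\label{sharpflat}
\|(f^\flat)'\|_{L^2}\lesssim L,\qquad
\|f^\sharp\|_{L^2_sH^2_\om}\lesssim K^{-\frac12}d,\qquad
\|f^\sharp\|_{L^\sigma_sL^\infty_\om}\lesssim K^{-\frac1\sigma}d
\end{equation}
for $\sigma\in\{2,4,6\}$, and the same holds for $g$. By \eqref{threshold} we have $d^2\le K$. Hence $K^{-1}d^\sigma\le L^2\le D$ for these values of $\sigma$.

Now set
\[
w:=f^\sharp(q,\om)+g^\sharp(p,\om),\qquad\phi:=\psi-w.
\]
From \eqref{sharpflat} and Lemma~\ref{annulus} we obtain
\begin{equation}\label{wbound}
\iint_\Sigma\big(w^2+|\na_\om w|^2+|\Delta_\om w|^2+w^4+w^6\big)+\int_{\Gamma\cap\Sigma}(w^4+\psi^4)\lesssim D.
\end{equation}
Since $\phi_q=\al+(f^\flat)'$ and $\phi_p=\be+(g^\flat)'$, it follows that
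\begin{equation}\label{phibound}
\iint_\Sigma\big(\phi_p^2+\phi_q^2+|\na_\om\phi|^2+\phi^2+\one_I\phi^4\big)\lesssim E+D,\qquad\int_{\Gamma\cap\Sigma}\phi^4\lesssim D.
\end{equation}
Because $w_{pq}=0$, the function $\phi$ solves
\begin{equation}\label{phieq}
\phi_{pq}=G=\rho^{-2}\NN(\phi)+F,\qquad F:=\rho^{-2}\big(\NN(\psi)-\NN(\phi)\big),
\end{equation}
and on $\Sigma$ we have
\begin{equation}\label{Fpoint}
|F|\lesssim|\Delta_\om w|+|w|^3+\one_I\phi^2|w|.
\end{equation}

Fix $\chi=\chi(\rho)\in C_0^\infty((\frac14,4))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac12,2]$. Define the finite quantities
\[
X:=\iint\chi^2F^2,\qquad M:=E+D+X.
\]

\begin{lem}[Flux estimate]\label{flux}
Let $\Phi(q_0):=\int_{q=q_0}\chi^2\one_I\phi^4$. There is a function $h$ with $\|h\|_{L^2(\R)}^2\lesssim M$ such that
\[
\Phi(q_0)\lesssim M+M^{\frac12}h(q_0).
\]
If $u$ is radial, then $\Phi(q_0)\lesssim M$. The same statements hold on the cones $\{p=p_0\}$.
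\end{lem}

\begin{proof}
Multiply \eqref{phieq} by $\chi^2\phi_q$ and integrate over $\{q<q_0\}$. The left side equals $\frac12\iint_{q<q_0}(\chi^2)'\phi_q^2=O(M)$. The term containing $F$ is $O(M)$ by the Cauchy--Schwarz inequality. So \eqref{ibp} and \eqref{phibound} give
\begin{equation}\label{flux1}
\Big|\int_{q=q_0}\chi^2\rho^{-2}\Big(|\na_\om\phi|^2+\frac\mu2\one_I\phi^4\Big)\Big|\lesssim M.
\end{equation}
If $u$ is radial, then $\na_\om\phi=0$, and \eqref{flux1} is the claim.

In general, we next multiply \eqref{phieq} by $\chi^2\phi_p$ and integrate over the same region. The left side is now $\frac12\int_{q=q_0}\chi^2\phi_p^2+O(M)$. The right side is $O(M)$ by the second formula in \eqref{ibp}. Integrating $\partial_q(\chi^2\phi^2)$ over $\{q<q_0\}$ as well, we find
\begin{equation}\label{flux2}
\int_{q=q_0}\chi^2\big(\phi_p^2+\phi^2\big)\lesssim M.
\end{equation}

Finally, multiply \eqref{phieq} by $\chi^2\phi$ and integrate over the single cone $\{q=q_0\}$. This gives
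\[
\int_{q=q_0}\chi^2\rho^{-2}\big(|\na_\om\phi|^2+\mu\one_I\phi^4\big)=\int_{q=q_0}\big((\chi^2\phi)_p\,\phi_q+\chi^2\phi F\big).
\]
By \eqref{flux2}, the right side is $O(M^{1/2}h(q_0))$, where
\[
h(q_0)^2:=\int_{\{q=q_0\}\cap\Sigma}\big(\phi_q^2+\chi^2F^2\big).
\]
Subtracting the integral in \eqref{flux1} removes the angular term and leaves the bound on $\Phi$. Time reversal gives the statements for $\{p=p_0\}$.
\end{proof}

\begin{cor}\label{Xbound}
If $\e$ is small enough, then $X\lesssim\e^2E+D$.
\end{cor}

\begin{proof}
By Lemma~\ref{flux} and \eqref{sharpflat},
\begin{align*}
\iint\chi^2\one_I\phi^4(f^\sharp)^2&\le\int\Phi(q)\|f^\sharp(q)\|_{L^\infty_\om}^2\,dq\\
&\lesssim M\big(\|f^\sharp\|^2_{L^2_sL^\infty_\om}+\|f^\sharp\|^2_{L^4_sL^\infty_\om}\big)\lesssim MK^{-\frac12}d^2.
\end{align*}
In the radial case the $L^4_s$ norm is absent, and the bound is $MK^{-1}d^2$. In both cases it is $MK^{-2/\kappa}d^2$, which is at most $\e^2M$ by \eqref{threshold}. The same argument applies to $g^\sharp$. Together with \eqref{wbound} and \eqref{Fpoint}, this yields
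\[
X\lesssim D+\e^2(E+D+X).
\]
The last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pairings}]
Let $b=a\rho$. Since $G=\al_p$ and $f^\flat$ does not depend on $p$,
\[
\Big|\iint bG(f^\flat)'\Big|=\Big|\iint b'\al\,(f^\flat)'\Big|\lesssim E^{\frac12}D^{\frac12}.
\]
For the rough part we write $(f^\sharp)'=\psi_q-\phi_q$. We use \eqref{null} for the term $G\psi_q$ and \eqref{phieq} for the term $G\phi_q$. By \eqref{ibp},
\[
\iint bG(f^\sharp)'=\iint(b\rho^{-2})'\big(W(\psi)-W(\phi)\big)-\iint bF\phi_q+O(D).
\]
We have
\[
|W(\psi)-W(\phi)|\lesssim|\na_\om\psi||\na_\om w|+|\na_\om w|^2+\one_I|\psi|^3|w|+w^4.
\]
So by \eqref{wbound} the first integral on the right is $O(E^{1/2}D^{1/2}+E^{3/4}D^{1/4}+D)$. Since $\chi=1$ on the support of $b$, \eqref{phibound} and Corollary~\ref{Xbound} give
\[
\Big|\iint bF\phi_q\Big|\lesssim X^{\frac12}(E+D)^{\frac12}\lesssim\e^{-1}X+\e(E+D)\lesssim\e E+\e^{-1}D.
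\]
By Young's inequality, all these terms are $O(\e E+\e^{-3}D)$. This proves the bound on the first pairing. The second follows by time reversal.

For the third pairing, the contribution of $g^\flat$ is $O(E^{1/2}D^{1/2})$ by the Cauchy--Schwarz inequality. For $g^\sharp$ we integrate by parts in $p$, and then on the sphere:
\[
\iint a\,\al(g^\sharp)'=\iint a'\al\,g^\sharp-\iint a\rho^{-2}\big(\psi\,\Delta_\om g^\sharp-\mu\one_I\psi^3g^\sharp\big).
\]
By \eqref{sharpflat} this is $O(E^{1/2}D^{1/2}+E^{3/4}D^{1/4})$, and Young's inequality applies again.
\end{proof}

\section{Coercivity via a virial identity}\label{s:virial}

We call a positive, locally Lipschitz function $m(\rho)$ \emph{admissible} if $|\rho m'|\le\eta m$.

\begin{prop}\label{coercive}
The parameters $\eta$ and $\e$ can be fixed, as absolute constants, so that every admissible $m$ satisfies
\[
\sum_km(2^k)E_k\lesssim\sum_km(2^k)D_k.
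\]
\end{prop}

\begin{proof}
The weights $\min(m,n,n\rho^{-\eta})$ are admissible and increase to $m$ as $n\to\infty$. By monotone convergence we may thus assume that $m$ is bounded and is $O(\rho^{-\eta})$ at infinity. In view of \eqref{qual} and the facts stated before it, all integrals below then converge absolutely, and no boundary terms arise at $\rho=0$ or at infinity.

Put
\begin{gather*}
\E:=\iint me\simeq\sum_km(2^k)E_k,\qquad\D:=\sum_km(2^k)D_k,\\
Y:=\iint m\rho^{-2}|\na_\om\psi|^2,\qquad V:=\iint m\rho^{-2}\one_I\psi^4,
\end{gather*}
and let $\mathcal R:=(\eta+\e)\E+\e^{-3}\D$. Proposition~\ref{pairings} and a dyadic partition of unity in $\rho$ give
\begin{equation}\label{errors}
\Big|\iint m\rho\,Gf'\Big|+\Big|\iint m\rho\,Gg'\Big|+\Big|\iint m\,\al g'\Big|\lesssim\mathcal R.
\end{equation}
Lemma~\ref{annulus} gives $\int_\Gamma m\rho^{-1}\psi^4\lesssim\sum_km(2^k)d_k^4\le\D$.

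Multiply $\al_p=G$ by $2\rho m\al=2\rho m(\psi_q-f')$ and integrate. By \eqref{ibp} and \eqref{errors},
\[
\iint(\rho m)'\al^2=2\iint\frac m\rho\,\NN(\psi)\psi_q-2\iint m\rho\,Gf'=2\iint\Big(\frac m\rho\Big)'W(\psi)+O(\mathcal R).
\]
The terms containing $m'$ are $O(\eta\E)$. Therefore
\begin{equation}\label{id1}
\iint m\al^2+Y+\frac\mu2V=O(\mathcal R).
\end{equation}
In the same way, multiplying $\be_q=G$ by $-2\rho m\be$ yields
\begin{equation}\label{id2}
\iint m\be^2+Y+\frac\mu2V=O(\mathcal R).
\end{equation}
Finally, multiply $\al_p=G$ by $m\psi$. Since $\psi_p=\be+g'$, we get
\[
-\iint m\al(\be+g')+\iint m'\al\psi=-Y-\mu V,
\]
and hence
\begin{equation}\label{id3}
\iint m\al\be-Y-\mu V=O(\mathcal R).
\end{equation}

When we add \eqref{id1}, \eqref{id2} and \eqref{id3}, the quartic terms cancel:
\[
\iint m(\al^2+\al\be+\be^2)+Y=O(\mathcal R).
\]
Thus $\iint m(\al^2+\be^2)+Y\lesssim\mathcal R$. Now \eqref{id1} gives $V\lesssim\mathcal R$, for either sign of $\mu$.

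It remains to bound $\iint m\rho^{-2}\psi^2$. Since $\psi$ vanishes at $r=0$ and $\partial_r=\partial_q-\partial_p$,
\[
\psi(t,r)=\big(f(t+r)-f(t)\big)+\big(g(t-r)-g(t)\big)+r\int_0^1(\al-\be)(t,\theta r)\,d\theta.
\]
For $r\simeq2^k$, Lemma~\ref{pieces} gives
\[
\|f(\cdot+r)-f\|_{L^2}\lesssim\sum_j\min\big(2^{\frac j2},2^{k-\frac j2}\big)c_j\le2^{\frac k2}d_k,
\]
and similarly for $g$. So the first two terms contribute $O(\sum_km(2^k)d_k^2)=O(\D)$. For the last term we use Minkowski's inequality and $m(\rho)\le\theta^{-\eta}m(\theta\rho)$. Its contribution is at most a constant times
\[
\Big(\int_0^1\theta^{-\frac{1+\eta}2}\,d\theta\Big)^2\iint m(\al-\be)^2\lesssim\mathcal R.
\]

We have shown that $\E\le C(\eta+\e)\E+C\e^{-3}\D$ with an absolute constant $C$. As $\E$ is finite, we conclude by fixing $\eta$ and $\e$ small.
\end{proof}

From now on $\eta$, $\e$ and $\de$ are absolute constants.

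\begin{cor}\label{local}
For every $k\in\Z$ we have $E_k\lesssim d_k^2+d_k^8$.
\end{cor}

\begin{proof}
Take $m(\rho)=\min(2^{-k}\rho,2^k\rho^{-1})^\eta$ in Proposition~\ref{coercive}. By Lemma~\ref{cost} and \eqref{envprop}, we have $D_j\lesssim2^{8\de|j-k|}(d_k^2+d_k^8)$. The sum over $j$ converges because $8\de<\eta$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

By Lemma~\ref{approx}, we may assume that $u$ is as in Section~\ref{s:rad}. Let
\[
S_k:=\iint_{\Sigma_k}\rho^{-2}\one_I\psi^4\le E_k,\qquad\text{so that}\qquad\|u\|_{L^4(I\times\R^3)}^4\lesssim\sum_kS_k.
\]

First suppose that $d_k\le1$. Rescale to $k=0$ and write $\psi=\phi+w$ as in Section~\ref{s:flux}. The Sobolev embedding $H^1\subset L^4$ holds on the four-dimensional cylinder $\Sigma_0$. So \eqref{phibound} gives $\iint_{\Sigma_0}\phi^4\lesssim(E_0+D_0)^2$. Also \eqref{sharpflat} gives $\iint_{\Sigma_0}w^4\lesssim L_0^4\le D_0^2$. By Lemma~\ref{cost} and Corollary~\ref{local}, we conclude that
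\[
S_k\lesssim(E_k+D_k)^2\lesssim d_k^4\qquad\text{if }d_k\le1.
\]

For the remaining scales, set $m(2^k)=\min(1,d_k^2)$ and interpolate $\log m$ linearly in $\log\rho$. By \eqref{envprop} we have $|\rho m'|\le2\de m$, so $m$ is admissible. Recall that $L_k=d_k$ when $i(k)=k$. Proposition~\ref{coercive} and Lemma~\ref{cost} then give
\[
\sum_{d_k>1}S_k\lesssim\sum_k\min(1,d_k^2)\big(L_k^2+d_k^4\big)\lesssim\sum_kd_k^4+\sum_kd_k^{2+\kappa}.
\]

Since $\|d\|_{\ell^{2+\kappa}}\le\|d\|_{\ell^4}\lesssim A$, the two cases together yield
\[
\|u\|_{L^4(I\times\R^3)}^4\lesssim A^4+A^{2+\kappa}.
\]
This is \eqref{radial} when $\kappa=2$, and \eqref{general} when $\kappa=4$. \qed

\section{Growth of the critical norm}

\subsection{Proof of Theorem~\ref{growth}}

As in \cite{MR}, the logarithm comes from counting scales that each carry a definite part of the norm.

Let $C_0$ be the norm of $\Box^{-1}:L^{4/3}\to L^4$, and fix $\eta_0>0$ with $C_0(5\eta_0)^3<\eta_0$. Then a nonnegative continuous function $y$ which starts at zero satisfies
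\begin{equation}\label{boot}
y\le4\eta_0+C_0y^3\quad\Longrightarrow\quad y\le5\eta_0.
\end{equation}
Let $u_L$ be the free wave with data $\vec u(0)$. Choose an integer $k_*\ge1$ such that $u_L$ has $L^4$ norm at most $\eta_0$ on
\[
\{|x|<2^{-k_*}\}\cup\{|x|\ge2^{k_*}\}\cup\{t\ge2^{k_*}\}.
\]

Fix $t_1\in(0,T_+)$. Let $I=[0,t_1]$, and define $d_k$ by \eqref{env}. Corollary~\ref{local} and Lemma~\ref{approx} give
\begin{equation}\label{sk}
\|u\|^4_{L^4(I\times\mathcal A_k)}\lesssim d_k^2+d_k^8.
\end{equation}
Call $k$ \emph{quiet} if $d_k\le\e_0$, where $\e_0\in(0,1)$ is an absolute constant chosen below. Let $N<\infty$ be the number of indices that are not quiet. We will prove that
\begin{equation}\label{count}
N\ge\tfrac12\mathcal L(t_1)-C(u)
\end{equation}
for $t_1$ near $T_+$. This implies \eqref{rate}, because
\[
\e_0N^{\frac1\nu}\le\|d\|_{\ell^\nu}\lesssim\|\vec u(0)\|_{\B_\nu}+\|\vec u(t_1)\|_{\B_\nu}.
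\]

We first show that the two sides of a quiet scale interact weakly. Let $k_0$ be quiet. Let $Z$ be either the ball $\{|x|<2^{k_0}\}$ or its complement, and let $J\subset I$ be an interval. By Lemma~\ref{offdiag}, \eqref{sk} and \eqref{envprop},
\[
\|\Box^{-1}(\one_{J\times Z^c}u^3)\|_{L^4(\R\times Z)}\lesssim\sum_k2^{-\frac{|k-k_0|}4}\big(\e_0^22^{8\de|k-k_0|}\big)^{\frac34}\lesssim\e_0^{\frac32}.
\]
We fix $\e_0$ so that
\begin{equation}\label{decouple}
\|\Box^{-1}(\one_{J\times Z^c}u^3)\|_{L^4(\R\times Z)}\le\eta_0.
\end{equation}

Among any $N+1$ consecutive integers, one is quiet. Hence $d_k\le2^{\de N}$ for all $k$, and there are quiet indices
\[
k_-\in[-k_*-N,-k_*],\qquad k_+\in[k_*,k_*+N].
\]
Put $Z_-=\{|x|<2^{k_-}\}$ and $Z_+=\{|x|\ge2^{k_+}\}$. By the Duhamel formula and \eqref{decouple}, the function $y(t)=\|u\|_{L^4([0,t]\times Z_\pm)}$ obeys $y\le2\eta_0+C_0y^3$ on $I$. So \eqref{boot} gives
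\begin{equation}\label{ends}
\|u\|_{L^4(I\times Z_\pm)}\le5\eta_0.
\end{equation}

\emph{Case 1: $T_+<\infty$.} Let $v$ be the free wave with $\vec v(t_1)=\vec u(t_1)$. For $t\ge t_1$ we have $v=u_L-\mu\Box^{-1}(\one_Iu^3)$. By \eqref{decouple} and \eqref{ends}, the $L^4$ norm of $v$ on $[t_1,T_+]\times Z_-$ is at most $3\eta_0$. Its norm on $[t_1,T_+]\times Z_-^c$ must then exceed $\eta_0$, since otherwise \eqref{boot} would give $u\in L^4([t_1,T_+)\times\R^3)$. Applying Lemma~\ref{annulus} to $\vec v(t)$ at each time, we obtain
\[
\eta_0^4\lesssim(T_+-t_1)\sum_{k\ge k_-}2^{-k}d_k^4\lesssim(T_+-t_1)\,2^{k_*+2N}.
\]
This proves \eqref{count} in this case.

\emph{Case 2: $T_+=\infty$.} Let $R=2^{k_+}$ and $B=\{|x|<R\}$. We claim that
\begin{equation}\label{windows}
\|u\|_{L^4([\tau,\tau+2R]\times B)}>\eta_0\qquad\text{whenever }2^{k_*}\le\tau\le t_1-2R.
\end{equation}
Suppose that this fails for some $\tau$. Let $\mathcal Q$ be the complement of $[0,\tau)\times B$ in $[0,\infty)\times\R^3$, and write
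\[
u=v-\mu\Box^{-1}(\one_{\mathcal Q}u^3),\qquad v:=u_L-\mu\Box^{-1}(\one_{[0,\tau)\times B}u^3).
\]
The set $\mathcal Q$ has three parts.
\begin{itemize}
\item On $[0,\infty)\times Z_+$ we have $\|v\|_{L^4}\le2\eta_0$, by \eqref{decouple}.
\item On $[\tau,\tau+2R]\times B$ we have $\|u\|_{L^4}\le\eta_0$, by assumption.
\item On $(\tau+2R,\infty)\times B$ the sharp Huygens principle gives $v=u_L$, so $\|v\|_{L^4}\le\eta_0$.
\end{itemize}
Thus \eqref{boot} applies to $y(T)=\|u\|_{L^4(\mathcal Q\cap\{t\le T\})}$. It follows that $u\in L^4([0,\infty)\times\R^3)$, contrary to hypothesis. This proves \eqref{windows}.

On the other hand, \eqref{sk} and \eqref{ends} give
\[
\|u\|_{L^4(I\times\R^3)}^4\lesssim1+(k_+-k_-)2^{8\de N}\lesssim_u2^N.
\]
Counting disjoint time intervals in \eqref{windows}, we find
\[
t_1\le2^{k_*}+2R\big(1+\eta_0^{-4}\|u\|_{L^4(I\times\R^3)}^4\big)\lesssim_u2^{2N}.
\]
This proves \eqref{count} and completes the proof. \qed

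\subsection{Sharpness}\label{s:sharp}

We verify \eqref{example}. Duyckaerts and Negro \cite[Section 1.2 and Lemma 2.1]{DN} show that if $U''+U=U^3$ on $(-\pi,\pi)$, then
\[
u(t,x)=\frac{2\,U(\arctan p+\arctan q)}{\ang p\ang q},\qquad\ang s:=(1+s^2)^{\frac12},
\]
is a global radial solution of the focusing equation, with $\vec u(t)\in\HH$. Take
\[
U(s)=\coth\frac{\pi-s}{\sqrt2},
\]
which solves the ODE and is comparable to $(\pi-s)^{-1}$ on $(-\pi,\pi)$.

For $t\ge0$, the quantity $\pi-\arctan p-\arctan q$ is comparable to $\ang p^{-1}$ if $p\ge0$, and to $1$ if $p\le0$. Hence
\[
u\simeq\ang t^{-1}\quad(r\le t),\qquad u\simeq\ang r^{-1}\ang{r-t}^{-1}\quad(r\ge t).
\]
It follows that
\[
\|u(t)\|_{L^4}^4\simeq\ang t^{-1},\qquad\|u^3(t)\|_{L^1}\lesssim1,\qquad\|u^3(t)\|_{L^2}\lesssim\ang t^{-\frac32}.
\]
The first relation gives the first half of \eqref{example}. By the Duhamel formula and Bernstein's inequality, the other two give
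\[
\|P_j(\vec u(t)-S(t)\vec u(0))\|_{\HH}\lesssim\int_0^t2^{\frac j2}\min\big(2^{-\frac{3j}2},\ang s^{-\frac32}\big)\,ds\lesssim\min\big(2^{\frac j2},1,2^{-j}t\big).
\]
Taking the $\ell^\nu$ norm in $j$ gives the second half.

\end{document}
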